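\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\PG}{P\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\sset}{\subseteq}
\newcommand{\piorb}{\pi_1^{\rm orb}}
\newcommand{\Pit}{\widetilde\Pi}
\newcommand{\Ghat}{\widehat G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lk}{Lk}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[A presentation of the monstrous braid group]{Artin groups, Borcherds products and a presentation of the monstrous braid group}
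\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a presentation for the orbifold fundamental group of the mirror complement in Allcock's $13$-dimensional ball quotient. It is the Artin group of the $Y_{555}$ diagram, extended by the diagram automorphisms, modulo four relations. Giving the generators order~$3$ yields a presentation of the corresponding arithmetic lattice in ${\rm PU}(13,1)$.

The main step is a Lefschetz theorem: the fundamental group is already that of a neighborhood of a union of $9$- and $7$-dimensional subballs, each of which uniformizes a moduli space of points on a line. We prove this by comparing different restrictions of Borcherds' automorphic form of weight~$12$. No machine computation is used.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

\noindent
Our subject is the fundamental group of a hyperplane complement in a nonpositively curved manifold. In \cite{A-completions}, Allcock treated many such spaces on a common footing, and suggested that groups arising this way deserve study alongside Artin groups. A basic obstacle is the lack of presentations. An Artin group is read off from a Weyl chamber, but a complex hyperbolic reflection group has no chamber. For ball quotients of large dimension, the presentations we know of come from recognizing the quotient as a moduli space. We treat the best-known example for which no such interpretation has been found.

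Let $\E=\Z[e^{2\pi i/3}]$ and $\theta=\sqrt{-3}$. Let $L$ be the Hermitian $\E$-lattice of signature $(13,1)$ that equals $\theta$ times its Hermitian dual. Its projective isometry group $\PG$ acts on the complex $13$-ball $\B$ and contains complex reflections of order~$3$. We write $\calH$ for the union of their mirrors, and
$$
G:=\piorb\bigl((\B-\calH)/\PG\bigr).
$$
A \emph{meridian} is an element of $G$ that encircles the image of $\calH$ once positively. This is the braid-like group of Allcock's ``monstrous proposal'' \cite{A-proposal}. He suggested there that $G$ should be the Artin group of the $Y_{555}$ diagram subject to some extra relations, and that in the presence of these relations one should recover the reflection group by giving the generators order~$3$. We find the relations.

The diagram $Y_{555}$ has a central node $a$ and three arms $b_i,c_i,d_i,e_i,f_i$, listed going outward. Its Artin group has one generator per node. Two generators braid if their nodes are joined, and otherwise commute. The group $S_3$ permutes the arms, and $\tau\in S_3$ exchanges arms $2$ and~$3$. We write
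$\D(x_1,\dots,x_n)=(x_1\cdots x_n)(x_1\cdots x_{n-1})\cdots x_1$ and
\begin{gather*}
\D_i=\D(c_i,d_i,e_i,f_i),\qquad \nabla_i=\D(d_i,e_i,f_i),\\
I=f_2e_2d_2c_2b_2\,a\,b_3c_3d_3e_3f_3,\qquad
Y=e_1d_1c_1b_1a\,b_2b_3\,ab_1c_1d_1e_1.
\end{gather*}

\begin{theorem}[=\ref{thm-presentation}]
\label{thm-presentation-INTRO}
$G$ is the quotient of $\Art(Y_{555})\rtimes S_3$ by the relations
\begin{gather}
(I\tau)^2=\D_1^2, \tag{R1}\label{R1}\\
\D(f_2,\dots,b_2,a,b_3,\dots,f_3)=\tau\D_1^6, \tag{R2}\label{R2}\\
(\tau b_2ab_1c_1d_1e_1f_1)^8=\nabla_2^4\nabla_3^4, \tag{R3}\label{R3}\\
\bigl[\,I^4\D_1^{-4},\ Yf_1Y^{-1}\bigr]=1. \tag{R4}\label{R4}
\end{gather}
The sixteen Artin generators are meridians.
\end{theorem}

\noindent
By \eqref{R2}, these sixteen meridians already generate $G$.

\begin{corollary}[=\ref{cor-lattice}]
$\PG$ is the quotient of $\Art(Y_{555})\rtimes S_3$ by \eqref{R1}--\eqref{R4} and $a^3=1$.
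\end{corollary}

\noindent
Setting $a^2=1$ instead presents the quotient with which the proposal is concerned. That quotient is not our subject, and we use no property of the monster.

Here is what was known. Basak \cite{Basak-II} found $26$ meridians satisfying the Artin relations of the incidence graph of $P^2\F_3$, and Allcock and Basak \cite{AB-braidlike}\cite{AB-generators} proved that they generate $G$. In \cite{AB-DM} they found further relations, by working out the fundamental group of a neighborhood of a $9$-ball; see also Heckman \cite{Heckman}. Our lemma~\ref{lem-Pi1} is a version of their calculation. They point out that no presentation of $G$ was known. The $4$-dimensional analogue of our problem concerns the moduli space of cubic surfaces, and was solved by Looijenga \cite{Looijenga-Artin} and in another way by Allcock, Basak and Looijenga \cite{ABL}.

The difficulty is in knowing when one has found all the relations. An intersection of mirrors has a \emph{type}, which is a sum of diagrams $A_1,\dots,A_4$. Let $Z$ be the union of the intersections of types $A_4$ and $A_3^2$. These are balls of dimensions $9$ and~$7$.

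\begin{theorem}[=\ref{thm-Z}]
\label{thm-Z-INTRO}
If $U$ is a regular neighborhood of $Z$, then $U-\calH$ is connected and $\pi_1(U-\calH)\to\pi_1(\B-\calH)$ is an isomorphism.
\end{theorem}

\noindent
Both kinds of ball occur in the work of Deligne and Mostow, so this reduces theorem~\ref{thm-presentation-INTRO} to calculations with braids.

The idea of applying a Lefschetz theorem to this ball quotient is due to Looijenga \cite{Looijenga-monster}, whose paper is the closest to ours. He reduced the study of its branched covers to a neighborhood of the strata of dimension${}\leq3$. He also raised the question whether a neighborhood of the $10$-dimensional stratum of type $A_3$ has the same orbifold fundamental group as the whole, once the meridians are given order~$2$. Theorem~\ref{thm-Z-INTRO} is a statement of this kind for a smaller locus, with no relation imposed on the meridians. The new point is that the small strata outside $Z$ contribute nothing. To show this we place each of them in a larger stratum, on which the locus already treated is the zero set of an automorphic form. Most of these forms are ratios of restrictions of Borcherds' form along different lattice embeddings, a device used for another purpose by Laza and O'Grady \cite{LO}.

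Section~\ref{sec-background} fixes notation. Section~\ref{sec-Lefschetz} contains the topological tools and section~\ref{sec-forms} the automorphic forms, and we combine them in section~\ref{sec-reduction} to prove theorem~\ref{thm-Z-INTRO}. The $9$-balls give the first two relations (section~\ref{sec-9}) and the $7$-balls give the other two (section~\ref{sec-7}).

\section{Background and Conventions}
\label{sec-background}

\noindent
Our $\E$-lattices have inner products in $\theta\E$. Such a lattice $K$ is an even $\Z$-lattice under $\frac23\,{\rm Re}\langle\,,\rangle$. Norms, the dual $K^\#$ and the discriminant form $K^\#/K$ always refer to this real structure. We use \cite{Nikulin} for gluing and \cite{SPLAG} for particular lattices and codes. An indefinite $\E$-lattice with $K^\#=K$ is determined by its signature \cite{Basak-I}. We write $H$ for the one of signature $(1,1)$.

A \emph{root} is a vector of norm~$2$, and the mirrors are the orthogonal complements of the roots of $L$. They form a single $\PG$-orbit (see \cite{A-proposal}). A positive-definite $\E$-lattice spanned by roots is a sum of copies of four lattices, of ranks $1,\dots,4$ \cite{A-Y555}. We call them $A_1,\dots,A_4$ after their diagrams. Their real forms are the root lattices $\mathsf A_2,\mathsf D_4,\mathsf E_6,\mathsf E_8$. They have $1$, $4$, $12$, $40$ mirrors and discriminant groups $\F_3,\F_4,\F_3,0$, whose nonzero classes have minimal norms $\frac23,1,\frac43$. We have $L\cong A_4^3\oplus H$.

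Let $W_n$ be the reflection group of $A_n$ and $M_n\sset A_n\otimes\C$ its mirror complement. Then $\Aut A_4=W_4$ and $\Aut A_3=\{\pm1\}\times W_3$, and $W_3$ acts trivially on the discriminant group. The discriminant of $W_n$ is that of $S_{n+1}$ \cite{OS}, so $\pi_1(M_n/W_n)$ is the braid group $\Br_{n+1}$. Its full twist is the path of scalars $e^{it}$, with $0\leq t\leq\pi/3$ if $n=4$ and $0\leq t\leq2\pi/3$ if $n=3$.

A \emph{flat} $F$ is a nonempty intersection of mirrors, or $\B$ itself. Its \emph{type} is the lattice $R(F)$ spanned by the roots orthogonal to it, and $L_F:=R(F)^\perp$. We write $F^\circ$ for $F$ minus all smaller flats. We call $F$ \emph{unglued} if $R(F)$ is primitive in $L$, and otherwise \emph{glued}. A \emph{hyperplane} of $F$ is a flat of codimension one in it. It is \emph{merging} if it is cut out by a root not orthogonal to $R(F)$. If a flat $E\sset F$ lies in no merging hyperplane then $R(E)=R(F)\oplus R'$ with $R'\sset L_F$.

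Suppose $F$ has type $A_1^aA_2^bA_3^c$. The saturation of $R(F)$ is described by two codes. One is ternary, of dimension $k$ say, and we give it length $a+2c$ by writing each $A_3$ coordinate twice. The other is over $\F_4$, of length $b$ and dimension $k'$. The saturation is even and has no roots outside $R(F)$, so the minimal weights are at least $6$ and~$4$. The discriminant group of $L_F$ is $\F_3^{a+c-2k}\oplus\F_4^{b-2k'}$. Comparing with the rank of $L_F$ gives
\begin{equation}
\label{eq-bounds}
s:=a+b+2c-k\leq7,\qquad b-2k'\leq14-a-2b-3c.
\end{equation}
Moreover $s=7$ just if all inner products in $L_F$ lie in $3\E$. This property passes to smaller flats, and implies that $L_F$ contains no $A_2$. There is no ternary $[7,2,6]$ code, so by shortening,
\begin{equation}
\label{eq-Griesmer}
\hbox{a ternary $[n,k,{\geq}\,6]$ code with $n\geq7$ has $n-k\geq6$.}
\end{equation}

A \emph{cusp} is the line of a primitive null vector $\rho\in L$. We write $\B^*$ for $\B$ together with its cusps, in the Satake topology, and $F^*$ for the closure of $F$ there. The roots of $N=\rho^\perp/\rho$ span one of $A_4^3$, $A_3^4$, $A_2^6$, $A_1^{12}$ or $0$, called the type of the cusp \cite{A-Y555}. In the three middle cases the glue code of $N$ is the tetracode, the hexacode and the ternary Golay code. A root of $N$ outside the span of $R(F)$ lifts to a root defining a hyperplane of $F$ through $\rho$. This proves:

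\begin{lemma}
\label{lem-cusp}
If a cusp of $F$ lies on no merging hyperplane, then $R(F)$ spans the same space as some of the components of its type, and the other components embed in $L_F$. \qed
\end{lemma}

Triangulate $\B^*/\PG$ compatibly with flats, cusps and isotropy groups, lift to $\B^*$, and subdivide barycentrically. If $A$ is a union of flats and cusps, its \emph{star} is the union of the open stars of the vertices lying in $A$. We define $U(A)$ as its star minus all mirrors and cusps. Caution: it matters which cusps belong to $A$. If $A$ contains a cusp then $U(A)$ contains a whole horoball, minus mirrors. For closed subsets of $\B\cup\Sigma$, where $\Sigma$ is a fixed set of cusps, $U$ commutes with unions and intersections. When a set $A$ is under discussion, each flat is understood to contain those of its cusps that lie in~$A$.

\begin{theorem}[\cite{DM}\cite{Mostow}\cite{Thurston}; see also \cite{A-Leech}\cite{AB-DM}]
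\label{thm-DM}
Let $K=A_4^2\oplus H$. The Baily-Borel compactification of the quotient of its $9$-ball by $P\!\Aut K$ is the GIT moduli space of unordered $12$-tuples in $\C P^1$. The mirror complement corresponds, as an orbifold, to tuples of distinct points. A flat of type $\bigoplus A_{m_i-1}$ corresponds to tuples with multiplicities $m_i\leq5$.
\end{theorem}

So meridians are half-twists. If $E$ is a flat of the $9$-ball, then $E^\circ$ modulo its stabilizer is the moduli space of configurations with the given multiplicities. The part of the mirror complement near $E^\circ$ has as orbifold fundamental group the stabilizer, in the mapping class group, of the curves surrounding the clusters. We use standard facts about these groups from \cite{Birman}.

Theorem~\ref{thm-DM} also applies to some flats that lie in no $9$-ball. Suppose the saturation of $R(F)$ has the same rank and discriminant form as a root lattice $A_4\oplus R'$. Gluing $L_F$ to $A_4\oplus R'$ gives another copy of $L$. This identifies $F$ with a flat of type $R'$ in the $9$-ball, which we call a \emph{Deligne-Mostow model} of $F$. The hyperplanes of $F$ and of its model may differ.

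\section{A Lefschetz Theorem for Flats}
\label{sec-Lefschetz}

\noindent
A \emph{form} on $F$ means a nonzero holomorphic automorphic form of positive weight, for a finite-index subgroup of $\Aut L_F$. If $\dim F\geq2$ then its zero set in $F^*$ is the closure of its zero set in $F$. The real form of $L$ is $I\!I_{26,2}$. Borcherds \cite{Borcherds} constructed an automorphic form of weight $12$ for that lattice, whose zeros are simple and lie exactly on the hyperplanes of the norm~$2$ vectors. Its restriction $\Phi$ to $\B$ is a form with divisor $3\calH$.

The next lemma is the usual Morse-theoretic proof of the Lefschetz theorem, carried out in a thin tube around $F$ with the mirrors removed.

\begin{lemma}
\label{lem-Lefschetz}
Let $f$ be a form on a flat $F$ of dimension $d$, with zero set $D\sset F^*$ a union of flats and cusps. Then $\bigl(U(F\cup D),U(D)\bigr)$ is $(d-1)$-connected.
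\end{lemma}

\begin{proof}
Let $w$ be the weight of $f$. We work modulo a torsion-free finite-index subgroup of the stabilizer of $F$ that preserves the Petersson norm $\|f\|$. Let $\phi$ be $\log\|f\|^2$ composed with the orthogonal projection $\B\to F$, and let $\delta=\tanh^2d(\,\cdot\,,F)$. At a cusp of $F$, $\phi$ tends to $-\infty$ or $+\infty$ according to whether or not the cusp lies in $D$.

Take ball coordinates $(z,u)$ with $F=\{u=0\}$, so $\delta=|u|^2/(1-|z|^2)$. We may move any given point to $z=0$. On the $d$-dimensional space $du=0$ at that point, we have $\partial\delta=0$. Away from the zeros of $f$ and $\Phi$, the Levi forms of $\phi$, $\delta$ and $-\log\|\Phi\|^2$ on this space are $-w$, $\delta$ and $12/(1-\delta)$ times $|dz|^2$. Now consider
$$
g=\chi(\phi)+\tfrac w2\log(\delta+\epsilon_0)-\eta\log\|\Phi\|^2,
$$
where $\epsilon_0>0$, $0<\eta<w/48$, and $\chi$ is concave with $\chi'\geq1$ and $|\chi(t)-t|\leq1$. Wherever $\delta\leq\frac12$, the Levi form of $g$ has at least $d$ negative eigenvalues. So critical points there have index${}\geq d$, even after a small perturbation.

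Suppose given a disk of dimension${}<d$ in $U(F\cup D)$, with boundary in $U(D)$. We may push it toward $F\cup D$, linearly in each simplex. During this homotopy $\phi$ stays below some constant $c$. Choose $c_0\ll0$ and then $\epsilon_1\leq\frac12$ so that the compact set
$$
T=\{c_0\leq\phi\leq c+w+3,\ \delta\leq\epsilon_1\}
$$
lies in the star of $F$, and both $T\cap\{\phi=c_0\}$ and $F\cap\{\phi\leq c_0\}$ lie in the star of $D$. Choose $\epsilon_0\ll\epsilon_1$. After pushing the disk far enough, its boundary has $\phi<c_0$, its part with $\phi\leq c_0$ lies in $U(D)$, and the rest has $\delta<\epsilon_0$.

For small $\eta$, this last part lies in
$$
T'=\{x\in T\mid g(x)\leq c+2+\tfrac w2\log2\epsilon_0\}.
$$
The set $T'$ is compact, and it misses $\calH$ and the walls $\delta=\epsilon_1$ and $\phi=c+w+3$ of $T$. Take $\chi(c_0)=c_0$, with $\chi'(c_0)$ so large that the downward gradient of $g$ points out of $T'$ along $\phi=c_0$. By Morse theory, $T'$ is got from $T'\cap\{\phi=c_0\}$ by attaching cells of dimension${}\geq d$. So the disk compresses into $U(D)$.
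\end{proof}

To pass from one flat to a union of flats we use a standard variant of the nerve theorem. We recall that the product of an $(\ell-1)$-connected pair and an $(m-1)$-connected pair is $(\ell+m-1)$-connected.

\begin{lemma}
\label{lem-nerve}
Suppose a manifold $X$ is the union of open sets $X_0$ and $X_p$, where $p$ runs over a poset $P$ of finite height and $X_p\supseteq X_q$ if $p\leq q$. Suppose that for $x\notin X_0$ the set $\{p\mid x\in X_p\}$ has a largest element. Suppose also that for each $p$ there are $\ell,m\geq0$, with $\ell+m\geq n$, such that $P_{<p}$ is $(\ell-2)$-connected and $(X_p,X_p\cap X_0)$ is $(m-1)$-connected. Then $(X,X_0)$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
Attach $\bigcup_pX_p\times|P_{\leq p}|$ to $X_0$ by projecting the part that lies over $X_0$. The result is homotopy-equivalent to $X$, by the projection lemma for homotopy colimits, because the fibers over $X-X_0$ are cones. It is built from $X_0$ by attaching the pairs $(X_p,X_p\cap X_0)\times(|P_{\leq p}|,|P_{<p}|)$ in order of height. Each of these is $(n-1)$-connected.
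\end{proof}

We call an inclusion $A\sset A'$ \emph{inert} if $U(A)\to U(A')$ is an equivalence of fundamental groupoids. This means that covering spaces and their maps extend uniquely. In the rest of this section $A$ is a $\PG$-invariant union of flats and cusps, and $\calF$ is a $\PG$-invariant family of flats of one dimension. For a flat $E$, we write $\Lk(E)$ for the poset of flats that strictly contain $E$ and lie in a member of $\calF$.

\begin{lemma}
\label{lem-step}
The inclusion $A\sset A\cup\bigcup\calF$ is inert if
\begin{enumerate}
\item
for each $F\in\calF$, $A\cap F^*$ is the zero set of a form; and
\item
for each flat $E\not\sset A$ lying in a member of $\calF$, $\Lk(E)$ is $(1-\dim E)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply lemma~\ref{lem-nerve} to the sets $U(E)$, with $n=3$. Restricting the form to $E$ and applying lemma~\ref{lem-Lefschetz} shows that we may take $m=\dim E$.
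\end{proof}

In two situations we will have to glue by hand. Let $Z_4\sset Z$ be the union of the flats of type $A_4$. In the first situation $A\cap\B=Z$ and $\calF$ consists of the flats of type $A_2^3A_3$. In the second $A=Z_4$ and $\calF$ consists of the flats of type $A_3^2$. Outside $A$, members of $\calF$ intersect only in \emph{double} flats (type $A_2^4A_3$, resp.\ $A_3^3$) and \emph{triple} flats (type $A_2^5A_3$, resp.\ $A_3^4$).

\begin{lemma}
\label{lem-glue}
In either situation, let $V$ be a covering space of $U(A)$. Then $V$ extends over $U(A\cup\bigcup\calF)$, provided that:
\begin{enumerate}
\item
for each $F\in\calF$, $V|_{U(F\cap A)}$ extends to a covering $V_F$ of $U(F)$;
\item
each double flat $E$ meets $A$, and over $U(E)$ the various $V_F$ are isomorphic by maps that are the identity over $U(E\cap A)$; and
\item
if three members of $\calF$ contain a triple flat and meet pairwise in distinct double flats, then near the triple flat the three isomorphisms compose to the identity.
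\end{enumerate}
Condition {\rm(c)} is automatic for a triple flat that meets $A$.
\end{lemma}

\begin{proof}
Each $U(E)$ is connected. So the isomorphisms in (b) are unique, hence compatible, and the last assertion also follows. The double flats through a triple flat are the vertices of a complete graph, whose edges are the members of $\calF$ through it. Its fundamental group is generated by triangles, so (c) lets us identify all these $V_F$ consistently.
\end{proof}

\section{Automorphic Forms}
\label{sec-forms}

\noindent
Suppose the divisor of a form is a union of hyperplanes. Its \emph{quasi-pullback} to a subball is got by dividing by the equations of the hyperplanes containing that subball, and then restricting \cite{BKPS}. Each linear factor removed raises the weight by one. We write $\Phi_F$ for the quasi-pullback of $\Phi$ to $F$. It vanishes exactly on the hyperplanes of $F$, and has weight $12+3m$ if $m$ mirrors contain $F$.

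More generally, let $M$ be any positive-definite even $\Z$-lattice with the same rank and discriminant form as the saturation of $R(F)$. Gluing $L_F$ to $M$ gives $I\!I_{26,2}$ again, so Borcherds' form has another quasi-pullback $\Phi^M$ to $F$. Its weight is $12$ plus the number of pairs $\pm r$ of roots of $M$. Its order along a hyperplane is the number of pairs $\pm(v,u)\in L_F^\#\oplus M^\#$ of roots of the glued lattice for which $v$ defines that hyperplane. We write $D\sim w$ if for some $n>0$ there is a meromorphic automorphic form with divisor $nD$ and weight $nw$.

\begin{lemma}
\label{lem-merging}
Suppose $F$ is unglued, of type $A_2^4$, or $A_2^3A_3$, or $A_1^aA_2^bA_3^c$ with $a+b+2c=7$. Then some form on $F$ vanishes exactly on the merging hyperplanes.
\end{lemma}

\begin{proof}
For $A_2^4$ take $M$ to be the Barnes-Wall lattice, which has the discriminant form of $\mathsf D_4^4$. It has no roots, and its dual has minimal norm~$2$. So $\Phi^M$ has weight $12$ and vanishes just on the mirrors of the roots of $L_F$, to order~$3$. These are the nonmerging hyperplanes, since no root of $A_3$ is orthogonal to $A_2$. The required form is $\Phi_F/\Phi^M$, of weight $48$.

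Next suppose $F$ has type $A_1^7$, with roots $r_1,\dots,r_7$, and identify the discriminant group with $\F_3^7$. The roots of $L_F$ are the vectors $\theta v$, where $v\in L_F^\#$ has norm $\frac23$. The class of such a $v$ has weight $2$ or~$5$. Let $D$ be the sum of the hyperplanes of all these $v$. Let $D'$ be the part of $D$ where the weight is $2$, and $D_i$ the part where the $i$th coordinate vanishes. On $D'$, two $A_1$'s merge into an $A_3$. The only other hyperplanes are those on which some $r_i$ grows into an $A_2$. They are defined by the norm $\frac43$ vectors whose class is supported at $i$, and we call their sum $E_i$. Counting mirrors shows that $\Phi_F$ gives
$$
D+9D'+3\textstyle\sum_iE_i\sim11.
$$

The Coxeter-Todd lattice $K_{12}$ has no roots and has the discriminant form of $\mathsf A_2^6$. Its dual has minimal norm $\frac43$, attained by $756$ vectors. They lie in $252$ classes. Two in the same class have inner product${}\leq-\frac23$, so each class contains at most three of them, hence exactly three. Now replace all but the $i$th summand of $R(F)$ by $K_{12}$. The resulting $\Phi^M$ gives
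$$
D+3D_i+3E_i\sim5.
$$
Since $\sum_iD_i=2D+3D'$, summing over $i$ and subtracting the previous relation gives $D\sim2$. Therefore
\begin{equation}
\label{eq-K12}
3D'+\textstyle\sum_iE_i\sim3\qquad\hbox{and}\qquad D_i+E_i\sim1.
\end{equation}
The first of these is what we want.

Any other $F$ lies in a flat $F_0$ of one of these two types, with $R(F_0)$ meeting every component of $R(F)$. We take the quasi-pullback from $F_0$. Clearly it vanishes only on merging hyperplanes. It vanishes on all of them because an indecomposable root lattice is spanned over $\C$ by the roots not orthogonal to any given root.
\end{proof}

\begin{lemma}
\label{lem-threefold}
A flat $T$ of type $A_1^3A_2^2A_3$ carries a form whose zeros in $T$ are hyperplanes lying in $Z$.
\end{lemma}

\begin{proof}
Its codes are too short to be nonzero. So $T$ lies in an unglued flat of type $A_1^7$, with $r_1,r_2$ in the $A_3$ and $r_6,r_7$ in the two $A_2$'s. The divisor $D_1+E_1$ of \eqref{eq-K12} does not contain $T$, and we claim it meets $T$ inside $Z$. On $E_1$ the $A_3$ grows. On a weight $2$ component of $D_1$ there is a second $A_3$. A weight $5$ component of $D_1$ is the mirror of a root $r$ with $(r+\sum\pm r_i)/\theta\in L$, where the sum includes $r_6$ or $r_7$, say $r_6$. Since $r_6/\theta\notin A_2^\#$, the root $r$ is not orthogonal to that $A_2$, so the $A_2$ grows. In each case the type contains two different copies of $A_3$, so it contains $A_3^2$ or $A_4$.
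\end{proof}

\begin{lemma}
\label{lem-Golay}
Suppose $F$ has type $A_1^{10}$ and $k=4$. Then $F$ has no merging hyperplanes, and some form vanishes exactly on its hyperplanes with $s=7$. Every flat of $F$ lying in none of these has type $A_1^a$ and $s=6$.
\end{lemma}

\begin{proof}
A merging hyperplane would give a word of weight $1$ or $2$ in the dual code. Shortening the code on its support would contradict \eqref{eq-Griesmer}. So each hyperplane is the mirror of a root $r\in L_F$. Let $D$ be the sum of those with $r/\theta\in L_F^\#$, and $D'$ the sum of the others. The condition on $r$ says that it takes part in a new codeword, so $s=6$ on $D$ and $s=7$ on $D'$. The forms $\Phi_F$ and $\Phi^M$, with $M=\mathsf E_8\oplus\mathsf E_6^2$, give $D+D'\sim14$ and $28D+D'\sim68$. So $D'\sim12$. The last assertion holds because the roots defining $D$ have inner products in $3\E$, so those through a point are orthogonal or proportional.
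\end{proof}

\begin{lemma}
\label{lem-hexacode}
Suppose $F$ is glued of type $A_1^2A_2^4$. Then there is a form on $F$ whose zero set consists of all the cusps of $F$, some hyperplanes of type $A_2^4A_3$, and some of type $A_1A_2^5$ with $k'=1$. Every flat of $F$ not in its zero set has type $A_1^aA_2^b$, with any four of the $A_2$'s glued.
\end{lemma}

\begin{proof}
Let $F'\supseteq F$ be the glued flat of type $A_2^4$. Its dual code has no word of weight~$1$, so it has no merging hyperplanes. The saturation of $R(F')$ has the discriminant form of $A_4\oplus A_2^2$. In the resulting Deligne-Mostow model, $F$ parameterizes points $x,x',u,u',y,y'$ of multiplicities $3,3,2,2,1,1$. Consider the invariant
$$
[xx']^6[uu']^2[uy][uy'][u'y][u'y'].
$$
Some power of it is a form, because the GIT moduli space of $12$-tuples has Picard number one. It vanishes on every strictly semistable configuration. On stable ones it vanishes just when a double point meets the other double point or a simple point. Then the roots of $L_{F'}$ acquire an $A_3$, or an $A_2$ not glued to $R(F')$.

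Up to symmetry, the other collisions are as follows. The collision $y=y'$ gives an $A_1$, and $x=y$ gives no root of $L_{F'}$. Each of $x=u$ and $x=y=y'$ gives an $A_4$ in the model, containing $A_2\oplus A_2$ with index~$4$. So it gives an $A_2$ in $L_{F'}$ together with a new codeword. Therefore $k'=b-3$ off the zero set, and any four coordinates support a codeword.
\end{proof}

\section{Reduction to the Deligne-Mostow Flats}
\label{sec-reduction}

\begin{theorem}
\label{thm-Z}
The inclusion $Z\sset\B$ is inert.
\end{theorem}

The proof enlarges $Z$ a little at a time, and first we need a description of the cusps. Suppose the type of a cusp $\rho$ has components $N_1,\dots,N_n$. A small horoball meets only the mirrors through $\rho$. So $U(\rho)$ is homotopy-equivalent to a product $X$ of $n$ connected spaces, the complements of affine arrangements in the $N_i\otimes\C$.

A \emph{letter} in position $i$ means a lift of $N_i$ to $\rho^\perp$. It determines a point of the $i$th arrangement. A \emph{word} $w$ is a choice of letters in some of the positions, and $|w|$ is their number. It determines a flat through $\rho$. We write $X(w)$ for the part of $X$ where the chosen coordinates are near the chosen points, and $X_t$ for the union of the $X(w)$ with $|w|\geq t$. Each factor is got from the neighborhoods of its letters by attaching cells of positive dimension, so
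\begin{equation}
\label{eq-Xt}
(X,X_t)\hbox{ is $(n-t)$-connected.}
\end{equation}

After splitting $\rho^\perp$ as $N\oplus\E\rho$, a letter is an element of ${\rm Hom}(N_i,\E)\cong N_i^\#$, so it has a class in $N_i^\#/N_i$. Let $C$ be the glue code of $N$. The code of the flat of $w$ consists of the elements of $C$ that are supported on the positions of $w$ and orthogonal to the class of $w$. We call $w$ \emph{extendable} if its class is the restriction of an element of $C$. Since $C$ is self-dual, this holds just if every element of $C$ supported on these positions lies in the code of the flat.

\begin{proof}[Proof of theorem~\ref{thm-Z}]
At each stage $A$ means the set built so far, starting with $Z$. We show that each enlargement is inert.

{\it Step 1: the cusps of types $A_3^4$ and $A_4^3$.} In the first case $Z$ corresponds to $X_2$, and \eqref{eq-Xt} applies. In the second case $Z_4$ corresponds to $X_1$, and $(X,X_1)$ is $2$-connected. The flats of types $A_3^2$ and $A_3^3$ through $\rho$ correspond to products of three connected sets, each containing a letter. These products are $2$-connected relative to $X_1$. By lemma~\ref{lem-nerve}, adjoining them to $X_1$ does not change $\pi_1$. So van Kampen's theorem applies in both cases.

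{\it Step 2: the flats $F$ of type $A_2^3A_3$.} The merging hyperplanes of $F$ lie in $Z$. By \eqref{eq-bounds}, $L_F$ contains no $A_3$. By this and lemma~\ref{lem-cusp}, $A\cap F^*$ is the zero set of the form in lemma~\ref{lem-merging}. Since $F$ has dimension $4$ and the double flats have dimension $2$, lemma~\ref{lem-Lefschetz} gives conditions (a) and (b) of lemma~\ref{lem-glue} for any $V$. Lemma~\ref{lem-nerve}, with $n=2$, shows that an extension of $V$ is unique.

It remains to check (c) at a point of type $A_2^5A_3$. The three flats $F_1,F_2,F_3$ in question share the $A_3$ and two of the $A_2$'s. These, with one root from each remaining $A_2$, define a flat $T$ as in lemma~\ref{lem-threefold}. Let $D\sset A$ be the zero set of the form given there. We apply lemma~\ref{lem-Lefschetz} to this form three times. First, $V|_{U(D)}$ extends to a covering $V_T$ near $T$. Second, near each surface $T\cap F_i$ there is an isomorphism $V_T\cong V_{F_i}$ which is the identity near $D$. Third, the closure of each curve $T\cap F_i\cap F_j$ meets $D$. So near that curve, the composite $V_{F_i}\cong V_T\cong V_{F_j}$ is the isomorphism in (b). This proves (c).

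{\it Step 3: the unglued flats of type $A_2^4$.} We use lemma~\ref{lem-step}. The merging hyperplanes were added in step~2, and (a) follows as it did there. A flat $E$ as in (b) has type $A_1^aA_2^b$, with $b\leq6$ and $k'=b-4$ by \eqref{eq-bounds}. If $a>0$ then discarding the $A_1$'s contracts $\Lk(E)$. If $a=0$, it retracts $\Lk(E)$ to the poset of nonempty sets of $A_2$'s that can be deleted while leaving four unglued ones. These are the sets of coordinates onto which the code surjects. They form the independence complex of a matroid of rank $b-4$, which is $(b-6)$-connected. This suffices because $1-\dim E=2b-12$.

{\it Step 4: the cusps of type $A_2^6$.} Any four positions support just one line of the hexacode. So $A$ corresponds to the union $X'$ of the $X(w)$ with $w$ not extendable. Set $n=6$ and $t=3$, so that any $t$ positions determine a codeword. We apply lemma~\ref{lem-nerve} to $(X_t,X')$, taking $P$ to be the extendable words with $|w|\geq t$. Then $P_{<w}$ is $(|w|-t-2)$-connected. Also, $X(w)\cap X'$ is the set where some further coordinate is near a letter that disagrees with the codeword determined by $w$. So $(X(w),X(w)\cap X')$ has $n-|w|$ factors that are $0$-connected pairs. Therefore $(X_t,X')$ is $(n-t-1)$-connected. With \eqref{eq-Xt}, this shows that $(X,X')$ is $2$-connected.

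{\it Step 5: the glued flats of type $A_1^2A_2^4$.} Lemma~\ref{lem-hexacode} gives hypothesis (a) of lemma~\ref{lem-step}. In (b), $\Lk(E)$ consists of the proper subsystems of $R(E)$ with at least six components, at least four of which are $A_2$'s. If $E$ is a surface then this is nonempty. The other cases are $A_1^2A_2^5$, $A_2^6$ and $A_1A_2^6$. A maximal subsystem is got by deleting an $A_1$, or by shrinking an $A_2$ to one of its four $A_1$'s. By the nerve theorem we may replace $\Lk(E)$ by the complex whose simplices are the sets of these moves that can be made together. For the two curves, this has a complete multipartite spanning subgraph, so it is connected.

For the point $A_1A_2^6$, first take the simplices that shrink no $A_2$ in two ways. They form the cone on a complete $6$-partite graph. To this one adjoins, for each $A_2$, the join of the simplex on its four moves with the discrete set of the twenty other shrinking moves. Each of these six pieces is contractible and meets the rest in a connected graph. So $\Lk(E)$ is simply connected.

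{\it Step 6: the unglued flats of type $A_1^aA_2^bA_3^c$ with $a+b+2c=7$, $c\leq1$ and $b+c\leq3$.} These have dimension $6-b-c\geq3$. We add the seven types in decreasing lexicographic order of $(c,b)$.

Consider any flat outside $Z$ with $s=7$. If it has $b+c\geq4$, then it lies in a flat from step 2, 3 or~5. Otherwise it lies in a flat from this step with the same $b$ and $c$, got by deleting $k$ suitable $A_1$'s. Now, a merging hyperplane of one of our flats $F$ either lies in $Z$, or has $s=7$ and larger $(c,b)$. So it lies in $A$. Since $L_F$ contains no $A_2$, a flat $E\sset F$ in no merging hyperplane has the same $b$ and $c$ as $F$, and is not in $A$. For the same reason, lemma~\ref{lem-cusp} shows that the cusps off the merging hyperplanes are those of type $A_1^{12}$. So lemma~\ref{lem-merging} gives (a). The codimension of $E$ in $F$ is the dimension $k$ of its code. As in step~3, $\Lk(E)$ is the independence complex of a matroid of rank $k$. So (b) follows from $\dim F\geq3$.

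{\it Step 7: the cusps of type $A_1^{12}$.} Any seven positions support just one line of the Golay code, and determine a codeword. So step~4 applies with $n=12$ and $t=7$.

{\it Step 8: the flats of type $A_1^{10}$ with $k=4$.} By lemmas \ref{lem-cusp} and~\ref{lem-Golay}, every cusp of such a flat has type $A_1^{12}$. Adding a suitable eleventh letter gives a hyperplane through it with $s=7$. So lemma~\ref{lem-Golay} gives (a). If $E$ has type $A_1^a$ and $s=6$, then any ten of its components have $k=4$, by \eqref{eq-Griesmer}. So $\Lk(E)$ is the $(a-11)$-skeleton of a simplex, which gives (b).{\it Step 9: everything else.} We claim that $A$ now contains every flat of dimension${}\leq2$. We need only consider types $A_1^aA_2^bA_3^c$ with $c\leq1$, $a+2b+3c\geq11$ and $s\leq6$. If $b+c\geq4$ then the type contains $A_2^3A_3$ or $A_1^2A_2^4$, so steps 2, 3 and~5 apply. So suppose $b+c\leq3$. The ternary code has length $\nu=a+2c\geq11-2b-c$, and $s=\nu-k+b$. If $b\geq2$ then $\nu\geq5$, so $\nu-k\geq5$ and $s\geq7$. If $b=1$ then $\nu\geq8$, so $s\geq7$ by \eqref{eq-Griesmer}. If $b=0$ and $c=1$, then shortening on the doubled coordinate and using \eqref{eq-Griesmer} gives $s\geq7$ again. What remains is $A_1^a$ with $s=6$, which step~8 covers. This proves the claim.

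We now add the remaining flats in order of increasing dimension, ending with $\B$. Lemma~\ref{lem-step} applies with the form $\Phi_F$, whose zero set consists of the hyperplanes of $F$ and its cusps of nonzero type. We arrive at $\B$ together with these cusps, for which $U$ is all of $\B-\calH$.
\end{proof}

\section{The Relations from the \texorpdfstring{$9$}{9}-Balls}
\label{sec-9}

\noindent
In this section we compute $G_4:=\piorb(U(Z_4)/\PG)$. Write $L=A_4^3\oplus H$, and let $F_j$ be the flat orthogonal to the first $j$ summands. Every copy of $A_4$ in $L$ is a summand. So $F_j$ has no merging hyperplanes, and $U(F_j)\simeq M_4^j\times F_j^\circ$. By the uniqueness of self-dual lattices, every chain of flats of types $A_4^j$ is $\PG$-equivalent to part of $F_1\supseteq F_2\supseteq F_3$.

It is convenient to work with vectors rather than points. Let $\Pit_j$ be the orbifold fundamental group of the set of vectors representing points of $F_j^\circ$, modulo $\Aut L_{F_j}$. The path of scalars $e^{it}$, $0\leq t\leq\pi/3$, is a central element $\zeta_j$. For $j=1$ and $2$, the quotient by $\zeta_j$ is the mapping class group for multiplicities $(1^{12})$ and $(5,1^7)$. The orbifold fundamental group of $U(F_j)$ modulo the stabilizer of $F_j$ is
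$$
\Pi_j=\bigl((\Br_5\wr S_j)\times\Pit_j\bigr)\big/\langle\D_1^2\cdots\D_j^2\,\zeta_j\rangle.
$$
Integrating $\frac1{2\pi i}\,d\log\Phi_{F_j}$ defines the \emph{degree} $\Pit_j\to\Q$. Meridians have degree $1$. Since $\Phi_{F_j}$ is homogeneous of degree $-(12+120j)$, the element $\zeta_j$ has degree $-(2+20j)$. So for $j\leq2$ an element of $\Pit_j$ is determined by its mapping class and its degree. This is how we find all the exponents in our relations.

As basepoint we take $(v,v,v,h)$, with $h$ generic in $H\otimes\C$ and $v\in M_4$ very small. For later use we take $v=v_0+v_1$, with $v_0\in A_3\otimes\C$ much smaller than $v_1\in A_3^\perp\otimes\C$. The basepoint is fixed by the $S_3$ permuting the summands, so $S_3\sset\Pi_3$. Let $c_i,d_i,e_i,f_i$ be standard generators of the $i$th $\Br_5$, permuted by $S_3$, where $d_i,e_i,f_i$ move only $v_0$.

In $\Pit_2$, the elements $c_3,\dots,f_3$ are half-twists along a chain of arcs through five of the seven simple points. Extend this to a chain through all seven, giving meridians $a,b_3,c_3,\dots,f_3$. The arc of $a$ avoids the cluster of five points, so $a$ comes from $\Pit_3$ and commutes with $S_3$. The element $b_3$ commutes with the transposition $\sigma=(12)$. We define $b_1$ and $b_2$ as its conjugates under $S_3$. Now $S_3$ permutes the sixteen meridians as it does the nodes.

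\begin{lemma}
\label{lem-Pi1}
The group $\Pi_1$ is the quotient of $\Br_5\times\Br_{12}$, with standard generators $c_1,\dots,f_1$ and $f_2,\dots,a,\dots,f_3$, by the relations
$$
I\cdot f_3\cdots b_3\,a\,b_2\cdots f_2=\D_1^2,\qquad
\D(f_2,\dots,f_3)^2=\D_1^{12}.
$$
It contains $\tau$, which equals $\D(f_2,\dots,f_3)\D_1^{-6}$.
\end{lemma}

\begin{proof}
The $12$-tuple at the basepoint consists of two clusters of five points and two other points. The isometry $\tau$ acts on it by a M\"obius involution exchanging the clusters. Collapse each cluster to a point. Since $h$ is generic, $\tau$ becomes one of the three involutions that every $4$-tuple admits. So it also exchanges the two other points, and it preserves every simple closed curve up to isotopy. It therefore preserves the arc of $a$, and sends the arc of $b_3$ to a disjoint arc. So the eleven arcs form a chain through all twelve points, which $\tau$ reverses.

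The mapping class group is the quotient of the braid group of this chain by $f_2\cdots f_3\cdot f_3\cdots f_2$ and $\D(f_2,\dots,f_3)^2$. By degrees, the braid relations hold in $\Pit_1$, and these two words equal $\zeta_1^{-1}$ and $\zeta_1^{-6}$. The mapping class reversing the chain is $\D(f_2,\dots,f_3)$. Since $\tau$ has degree $0$, it equals $\D(f_2,\dots,f_3)\zeta_1^3$. Finally, $\zeta_1=\D_1^{-2}$ in $\Pi_1$.
\end{proof}

\begin{theorem}
\label{thm-G4}
$G_4$ is the quotient of $\Art(Y_{555})\rtimes S_3$ by \eqref{R1} and \eqref{R2}.
\end{theorem}

\begin{proof}
Call this quotient $G'$. Any two nodes lie in two of the arms, with $a$ included. So lemma~\ref{lem-Pi1} gives a homomorphism $G'\to G_4$.

By van Kampen's theorem, $G_4$ is the direct limit of the triangle of groups with vertex groups $\Pi_1,\Pi_2,\Pi_3$. The group of a chain of flats is the subgroup, preserving the chain, of the $\Pi_j$ of its smallest flat. We have $\Pi_2=\Pi_2^0\rtimes\langle\sigma\rangle$ and $\Pi_3=\Pi_3^0\rtimes S_3$, where $\Pi_j^0$ preserves each copy of $A_4$. These subgroups map to $\Pi_1$, so $G_4$ is generated by $\Pi_1$ and $\sigma$. Therefore $G'\to G_4$ is surjective.

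Lemma~\ref{lem-Pi1} also gives a homomorphism $\psi:\Pi_1\to G'$ preserving the names of the generators, with $\psi(\tau)=\tau$. Its restriction to $\Pi_2^0$ is $\sigma$-equivariant, because $\Pi_2^0$ is generated by the fourteen nodes other than $b_1$ and $b_2$. So its restriction to $\Pi_3^0$ is equivariant for both $\sigma$ and $\tau$, hence for $S_3$. It follows that $\psi$ extends compatibly to $\Pi_2$ and $\Pi_3$. This gives the inverse $G_4\to G'$.
\end{proof}

\section{The Relations from the \texorpdfstring{$7$}{7}-Balls}
\label{sec-7}

\noindent
Let $\Ghat$ be the group presented in theorem~\ref{thm-presentation-INTRO}. The quotient map $\psi:G_4\to\Ghat$ defines a $\PG$-equivariant principal $\Ghat$-bundle $V$ over $U(Z_4)$. We will extend it over $U(Z)$ using lemma~\ref{lem-glue}.

A flat $F$ of type $A_3^2$ is unglued, and $A_3^2$ has the discriminant form of $A_4\oplus A_1^2$. So $F$ has a Deligne-Mostow model, with two double points $x,x'$ and eight simple points $y_1,\dots,y_8$. Every isometry of the discriminant form is induced by one of $A_3^2$. It follows that all such $F$ are equivalent, and that every isometry of $L_F$ extends to $L$.

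Comparing norms in $L_F^\#$ relates $F$ to its model. The collisions $y_i=y_j$ are the nonmerging hyperplanes of $F$. The collision $x=x'$ is defined by vectors of norm $\frac23$, and gives the merging hyperplanes, where an $A_3$ grows into an $A_4$. The collisions of $x$ or $x'$ with $y_i$ are defined by vectors of norm $\frac43$. They are the mirrors of reflections of order~$2$ and are not hyperplanes of $F$. We call them \emph{false} hyperplanes, and write $F^{\circ\circ}$ for their complement in $F^\circ$. So $F\cap Z_4$ is the set where $x=x'$ or five of the $y_i$ collide. A further $A_3$ arises either from four of the $y_i$, or from three of them together with a double point. It is glued to $R(F)$ just in the second case.

We take $F$ to be the flat of the roots of $d_i,e_i,f_i$ for $i=2,3$, so
$$
L_F=A_4\oplus A_1\oplus A_1\oplus H,
$$
and $\tau$ exchanges the two $A_1$'s. The basepoint projects to $(v,v_1,v_1,h)$, which lies on a false hyperplane. We move it off by shrinking the second $v_1$ radially.

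\begin{lemma}
\label{lem-7-ball}
The pair $(U(F),U(F\cap Z_4))$ is $1$-connected, relation \eqref{R3} holds in $G$, and $V$ extends over $U(F)$.
\end{lemma}

\begin{proof}
Let $N$ be a regular neighborhood of $F\cap Z_4$ in $F$. Up to homotopy, $U(F)$ is the union of $U(F\cap Z_4)$ and $M_3^2\times F^\circ$, glued along $M_3^2\times(N\cap F^\circ)$. Every false hyperplane meets $N$, so a covering that agrees with $V$ there is unramified along it. Therefore we may work with $F^{\circ\circ}$ in place of $F^\circ$.

Let $\Gamma_F\sset\Aut L_F$ consist of the isometries acting on the discriminant group as $1$ or $\tau$ does. Projectively, this is the subgroup that preserves each of $x$ and $x'$. It extends to $L$, acting on $A_3^2$ as $1$ or $\tau$. Let $\Pit$ be the orbifold fundamental group of the vectors over $F^{\circ\circ}$, modulo $\Gamma_F$. It is a central extension of the mapping class group fixing $x$ and $x'$, by the path $\xi$ of scalars $e^{it}$, $0\leq t\leq2\pi/3$. The analogous group for $M_3^2\times F^{\circ\circ}$, modulo $W_3^2\rtimes\Gamma_F$, is $\Br_4^2\rtimes\Pit$. Projectivizing imposes $\xi=\nabla_2^{-2}\nabla_3^{-2}$. We define degrees using $\Phi_F$, which has weight $84$. So $\xi$ has degree $-28$.

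Write $s_1,\dots,s_7$ for $b_2,a,b_1,c_1,d_1,e_1,f_1$. Their arcs avoid the cluster of four points permuted by $d_2,e_2,f_2$. So they are represented in $N$, near the hyperplane $x=x'$, by half-twists along a chain through $y_1,\dots,y_8$. Let $C_k$ be the curve surrounding the last $k$ points of this chain. Let $t$ be the half-loop around the false hyperplane fixed by $\tau$. It lies in $N$, has degree $0$, and maps to $\tau\in G_4$.

We claim that $t$ is the Dehn twist about a curve surrounding $y_1$ and one double point, say $x$, which meets the chain in the standard way. To see this, let $z,z'$ be coordinates for the two $A_1$'s. Where they vanish, $x$, $x'$ and $y_1$ collide. The shape of this triple is measured by $(z'/z)^3+(z/z')^3$, with the value $\infty$ for $x=x'$ and $\pm2$ for the false hyperplanes. Our radial path is a simple arc from $2$ toward $\infty$. So the curve of $t$ lies in the disk bounded by $C_7$ and meets $C_8$ just twice. Any two such curves differ by a power of the half-twist exchanging $x$ and $x'$, which fixes the chain. This proves the claim.

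So $t,s_1,\dots,s_7$ are the standard generators of the mapping class group, which is the Artin group of type $B_8$ modulo its center. By degrees,
$$
\Pit=\bigl(\Art(B_8)\times\langle\xi\rangle\bigr)\big/\bigl((ts_1\cdots s_7)^8=\xi^{-2}\bigr).
$$
In particular \eqref{R3} holds in $G$. The $B_8$ relations among $\tau,s_1,\dots,s_7$ hold in $\Art(Y_{555})\rtimes S_3$. So we get a homomorphism $\Br_4^2\rtimes\Pit\to\Ghat$ that kills $\nabla_2^2\nabla_3^2\xi$ and agrees with $\psi$ on the generators.

It remains to show that $(N\cap F^{\circ\circ})/\Gamma_F$ is connected, with orbifold fundamental group generated by $t$ and the $s_i$. It is the union of three pieces, in which a curve surrounding $k=8$, $7$ or $5$ of the $y_i$ is short. The first two correspond to $x=x'$ and $x=x'=y_i$. All intersections of the pieces are nonempty and connected. So the group is generated by the groups of the pieces, which are the stabilizers of $C_8$, $C_7$ and $C_5$. The first is generated by the $s_i$. The stabilizer of $C_k$, for $k=7$ or $5$, is generated by the twist about $C_{k+1}$ and by those of $t,s_1,\dots,s_7$ that preserve $C_k$. That twist also preserves $C_8$, so it is a word in the $s_i$. All three assertions follow.
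\end{proof}

\begin{lemma}
\label{lem-double}
Condition {\rm(b)} of lemma~\ref{lem-glue} holds, and \eqref{R4} holds in $G$.
\end{lemma}

\begin{proof}
Let $E\sset F$ have type $A_3^3$. First suppose it is unglued, so that $y_5,\dots,y_8$ have collided. Its mapping class group is generated by $t,s_1,s_2,s_3$ and the twist about $C_5$. Each of these preserves $C_7$ or $C_8$. As in the previous proof, $(U(E),U(E\cap Z_4))$ is $1$-connected, which implies (b).

Now suppose $E$ is glued, so that $x,y_1,y_2,y_3$ have collided. Its third $A_3$ is that of $b_2,a,b_3$. The set $E\cap Z_4$ consists of the points where $y_4,\dots,y_8$ collide too. These form one orbit, so this time there is a condition to check.

Let $K$ be the saturation of $R(E)$. Its discriminant group has order $3$, and its nonzero classes have minimal norm $\frac83$. So $E$ has no merging hyperplanes and $U(E)\simeq M_3^3\times E^\circ$. Up to sign, the stabilizer of $E$ is the product of the subgroups of $\Aut K$ and $\Aut L_E$ that act trivially on the discriminant groups. So the orbifold fundamental group $\Xi$ of $U(E)$, modulo this stabilizer, is a central product $\Xi'\cdot\Xi''$. The factor $\Xi'$ comes from $M_3^3$, and the factor $\Xi''$ from the vectors over $E^\circ$. The amalgamation identifies the path of scalars in $\Xi''$ with an element of $\Br_4^3$, the subgroup of $\Xi'$ preserving each $A_3$. We write $\Xi^0$ for $\Br_4^3\cdot\Xi''$.

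Modulo scalars, $\Xi''$ is generated by $s_4,\dots,s_7$ and the twist $t'$ about the curve surrounding $y_8$ and $x'$. We have $t'^2=1$, because $t'$ goes around a false hyperplane, and also $(t's_7s_6s_5s_4)^5=1$. The second relation involves $t'$ an odd number of times. So $\Xi^0$ is generated by $\Br_4^3$, the group $\Br_5=\langle s_4,\dots,s_7\rangle$, and the meridian $m=t's_7t'^{-1}\in\Xi''$. Now set $u=s_6\cdots s_1ts_1\cdots s_6$. As a mapping class, $t'$ is $(s_7us_7)^{-1}$, and $(s_7u)^2=(us_7)^2$ in $\Art(B_8)$. So $m$ maps to $us_7u^{-1}$ in $\Pit$. Since $u$ maps to $Y\tau$, the image of $m$ is $Yf_1Y^{-1}$.

Next we identify the group $\Xi_p$ of a point $p\in E\cap Z_4$, meaning the orbifold fundamental group of $U(p)$ modulo the stabilizer of $p$. Here $L_E$ is the sum of $A_4$ and a negative line. Using the scalars on that line to undo the amalgamation gives $\Xi_p=\Xi'\times\Br_5$. We reach $p$ from the basepoint along $F\cap F_1$, by collapsing the curve around $x,y_1,y_2,y_3$. In the $12$-tuple description of $F_1$, this path collapses a third cluster of four points. Its braid group contains $b_2,a,b_3$, so it is the cluster of those three arcs. Therefore $\Xi_p$ is the subgroup of $\Pi_1$ preserving the curves around the three chains
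$$
f_2,e_2,d_2,\qquad b_2,a,b_3,\qquad d_3,e_3,f_3.
$$
The element $r=I^4\D_1^{-4}$ permutes these curves cyclically. It has order $3$ by lemma~\ref{lem-Pi1}, since $I^{12}=\D(f_2,\dots,f_3)^2$. Because $\Br_5$ is torsion-free, $r$ lies in $\Xi'$. So it commutes with $m$, which is \eqref{R4}.

Finally, the flats of type $A_3^2$ containing $E$ are $F$, $rF$ and $r^2F$. The bundle $V_F$ is unique, hence equivariant for the stabilizer of $F$. Let $\psi_F:\Xi^0\to\Ghat$ be its monodromy. That of $V_{rF}$ is
$$
g\mapsto\psi(r)\,\psi_F(r^{-1}gr)\,\psi(r)^{-1}.
$$
The two agree on $\Br_4^3\times\Br_5$, since both bundles equal $V$ near $p$. They agree on $m$ because \eqref{R4} holds in $\Ghat$. So the identity map near $p$ extends to an isomorphism over $U(E)$, equivariant for $\Xi^0$. By equivariance it is the identity near every point of $E\cap Z_4$.
\end{proof}

\begin{lemma}
\label{lem-triple}
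Condition {\rm(c)} of lemma~\ref{lem-glue} holds.
\end{lemma}

\begin{proof}
A flat of type $A_3^4$ in $F$ has multiplicities $(4,4,2,2)$, $(5,4,2,1)$ or $(5,5,1,1)$. In the first two cases it meets $Z_4$. So we need only treat the third case, in which its code has dimension~$2$. Its lattice is then $H$, so it has a cusp, necessarily of type $A_3^4$. In the notation of section~\ref{sec-reduction}, the flat is an extendable word $w_1w_2w_3w_4$. We already know (c) for the words that are not extendable. The three flats in (c) share a letter, say $w_1$.

Three words of the tetracode begin with the class of $w_1$, and any two of them differ in all other positions. One is the class of our word. Choose a letter $w_2'$ agreeing with the second, and letters $w_3',w_4'$ agreeing with the third. For $i=2,3,4$, choose a path in the $i$th factor of $X$ from near $w_i$ to near $w_i'$. Keeping the first coordinate near $w_1$, we get a map from a cube to $X$. Its faces, edges and vertices lie near flats of types $A_3^2$, $A_3^3$ and $A_3^4$.

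The bundles $V_F$, and the isomorphisms between them, define a covering of the boundary of the cube minus its vertices. The monodromy around a vertex is the composite appearing in (c). Only one of the eight vertices is an extendable word. So seven of the monodromies are trivial, and therefore so is the eighth.
\end{proof}

\begin{theorem}
\label{thm-presentation}
The map $G_4\to G$ induces an isomorphism $\Ghat\cong G$.
\end{theorem}

\begin{proof}
We apply lemma~\ref{lem-nerve} to the flats of types $A_3^2$, $A_3^3$ and $A_3^4$, with $(\ell,m)=(0,2)$, $(1,1)$ and $(2,0)$. It shows that $(U(Z),U(Z_4))$ is $1$-connected. So $G_4\to G$ is surjective, by theorem~\ref{thm-Z}. It factors through $\Ghat$, by theorem~\ref{thm-G4} and lemmas \ref{lem-7-ball} and~\ref{lem-double}.

By lemma~\ref{lem-glue} and the last three lemmas, $V$ extends over $U(Z)$. By theorem~\ref{thm-Z} it extends over $\B-\calH$. The extension is unique, so it inherits the actions of $\Ghat$ and $\PG$. Its monodromy is a homomorphism $G\to\Ghat$ whose composition with $\Ghat\to G$ is the identity of $\Ghat$.
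\end{proof}

\begin{corollary}
\label{cor-lattice}
$\PG\cong\Ghat/\langle\!\langle a^3\rangle\!\rangle$.
\end{corollary}

\begin{proof}
The kernel of $G\to\PG$ is $\pi_1(\B-\calH)$, which is generated by loops around the mirrors. These are cubes of meridians, and all meridians are conjugate to $a$.
\end{proof}

\begin{remarks}
(1) Theorem~\ref{thm-Z} is false with $Z_4$ in place of $Z$. To see this, take the $\F_2$-space with the nodes as basis and adjacency as its alternating form, and divide by the radical. Letting the nodes act by transvections defines a representation of $\Art(Y_{555})\rtimes S_3$ satisfying \eqref{R1} and \eqref{R2}. The right side of \eqref{R3} acts trivially. The left side adds $f_1+d_1+b_1+b_3$ to $c_2$, and this vector is not in the radical.

(2) We do not know whether \eqref{R4} follows from the other three relations. We also have not compared our sixteen meridians with the $26$ of \cite{Basak-II}.
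\end{remarks}

\end{document}
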